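\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ca}{ca}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\gr}{gr}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\Jabs}{J^{\mathrm{abs}}}
\newcommand{\cdh}{\mathrm{cdh}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

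\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation*}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{The cohomology annihilator of an isolated hypersurface singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The splitting theorems of Kn\"orrer and Herzog--Popescu hold because the Jacobian
ideal of a hypersurface annihilates its stable category of maximal Cohen--Macaulay
modules. We compute the whole annihilator of this category for every isolated complex
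hypersurface singularity. It is generated by the derivatives of the equation,
including those with respect to its coefficients, the upper half of the
$V$-filtration, and the part of the middle step that is orthogonal to Chern classes.
We give two applications. First, we find when the exponent in the Herzog--Popescu
theorem can be lowered, and answer an annihilation question of Dugas and Leuschke
outside a borderline case. Second, we show that the annihilator for the cone over a
smooth projective hypersurface counts its algebraic cohomology classes.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

Let $S=\CC[\![x_1,\dots,x_n]\!]$, let $f\in(x_1,\dots,x_n)^2$ have an isolated
critical point, and put $R=S/(f)$. For $a\geq2$ let $R^\#=S[\![y]\!]/(f+y^a)$ be the
$a$-fold branched cover. Its maximal Cohen--Macaulay (MCM) modules satisfy the
following theorem, due to Kn\"orrer for $a=2$ and to Herzog and Popescu in general.

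\begin{theorem}[\cite{Kn,HP}]\label{thm:KHP}
Every MCM $R^\#$-module $N$ satisfies
$\Omega_{R^\#}(N/y^{a-1}N)\cong N\oplus\Omega_{R^\#}(N)$, where $\Omega_{R^\#}$
denotes the first syzygy.
\end{theorem}

Dugas and Leuschke \cite[Lemma 2.2]{DL} show that $y^{a-1}$ can be replaced by $y^k$
exactly when $y^k$ kills $\Ext^1(N,-)$. Their question on the sharpness of a generation
bound for iterated covers \cite[Question 4.9]{DL} also leads them to ask whether a
given monomial kills all such functors. Both problems concern the \emph{cohomology
annihilator}
\[
\ca(R)=\{g\in R \mid g\Ext^1_R(M,-)=0\text{ for every MCM module }M\}
\]
of Iyengar and Takahashi \cite{IT}, which for these rings is the annihilator of the
stable category of MCM modules. It contains the Jacobian ideal
$J=(\partial f/\partial x_1,\dots,\partial f/\partial x_n)R$. For curves it was
computed by Esentepe.

\begin{theorem}[\cite{Es}]\label{thm:Es}
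If $n=2$, then $\ca(R)$ is the conductor of $R$ in its normalization.
\end{theorem}

Esentepe also treats iterated double covers of plane curves. We know of no earlier
formula for general $f$ in three or more variables.

Our formula has two ingredients. The first is the \emph{absolute Jacobian ideal}
\[
\Jabs=\big(\delta(f)\mid \delta\colon S\to S\text{ a derivation of rings}\big)R\,,
\]
in which $\delta$ is not required to be $\CC$-linear. It equals $J$ when $f$ is a
polynomial with algebraic coefficients. The second is the decreasing filtration by
ideals $V^\beta\subseteq R$ induced by the $V$-filtration of the Milnor algebra
\cite{SS}. If $f$ is weighted homogeneous of degree $1$ for weights $w_i$, then
$V^\beta$ is generated by $J$ and the monomials $x^b$ with $\sum(b_i+1)w_i\geq\beta$.

\begin{maintheorem}\label{thm:A}
For every $n$ and every $f$ as above,
\[
\Jabs+V^{>n/2}\ \subseteq\ \ca(R)\ \subseteq\ \Jabs+V^{n/2}\,.
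\]
In particular the three ideals coincide if $n/2$ is not a spectral number of $f$.
\end{maintheorem}

Adding the square of a new variable to $f$ does not change $R/\ca(R)$
(Lemma~\ref{lem:cover}). The next statement therefore locates $\ca(R)$ between the
two bounds in all cases. It uses the Chern class $\gamma(M)\in H^{n-1}_\m(R)$ of an
MCM module (Definition~\ref{def:trace}) and the Hodge ideals $I_p$ of Musta\c t\u a and
Popa \cite{MP}.

\begin{maintheorem}\label{thm:B}
Suppose $n=2p+2$ with $p\geq1$. Then $\Jabs+V^{n/2}=\Jabs+I_pR$, and
\[
\ca(R)=\{g\in \Jabs+I_pR \mid g\,\gamma(M)=0\text{ for every MCM module }M\}\,.
\]
\end{maintheorem}

We apply these results in two directions.

The first is to branched covers. Corollary~\ref{cor:monomial} decides which monomials
in $y_1,\dots,y_r$ annihilate the stable category of $f+y_1^{a_1}+\dots+y_r^{a_r}$,
apart from those on one hyperplane, in terms of the smallest spectral number of $f$.
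The exponent in Theorem~\ref{thm:KHP} turns out to be optimal unless $f$ is a simple
singularity, and the annihilation question in \cite{DL} can have either answer.

The second is to algebraic cycles.

\begin{maintheorem}\label{thm:C}
Let $Z\subseteq\PP^{2p+1}$ be a smooth hypersurface of degree $D\geq2$, with $p\geq1$,
and let $R$ be its completed homogeneous coordinate ring. Then $R/\ca(R)$ is graded and
vanishes in degrees above $m=(p+1)(D-2)$. The algebraic cycles span a subspace of
$H^{2p}(Z,\QQ)$ of dimension
\[
1+\dim_\CC\,(R/\ca(R))_m\,.
\]
\end{maintheorem}

The Hodge conjecture for $Z$ is thus equivalent to a formula for one value of the
Hilbert function of $R/\ca(R)$. This is why the Chern classes remain in
Theorem~\ref{thm:B}: replacing them by Hodge classes would prove that conjecture for
hypersurfaces, which we do not do.

By local duality, $\ca(R)$ is the annihilator of the traces of all endomorphisms of
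MCM modules. These traces are versions of the Kapustin--Li trace \cite{Mu,PV} and of
the semiregularity map \cite{BF}. In Section~\ref{sect:log} we show that they extend
to a resolution of singularities, which produces elements of $\ca(R)$. For the
opposite inclusion we need modules with prescribed traces. We obtain them in
Section~\ref{sect:K} from a theorem of Corti\~nas, Haesemeyer and Weibel, together
with the fact that projective modules over a local ring are free. This step was
suggested by the appearance of the groups $H^p_{\cdh}(\Omega^p)$ in the computation of
$NK_0$ in \cite{CHWW}. For the relation between Chern characters of matrix
factorizations and Hodge classes, see Brown and Walker \cite{BW}.

\begin{notation*}
MCM modules are finitely generated, and $\m$ is the maximal ideal of the local ring
under discussion. The $V$-filtration on the Milnor algebra $Q_f=S/(\partial f)$ is
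indexed so that it jumps at the spectral numbers, which lie in $(0,n)$. The ideal
$V^\beta\subseteq R$ is the image of the preimage of $V^\beta Q_f$ in $S$, and
$V^{>\beta}=\bigcup_{\beta'>\beta}V^{\beta'}$. Besides the weighted homogeneous formula
above, we use two properties of this filtration.
\begin{enumerate}[\quad(V1)]
\item If $f$ and $f'$ are in disjoint sets of variables, then
$V^\beta Q_{f+f'}=\sum_{\beta_1+\beta_2=\beta}V^{\beta_1}Q_f\otimes V^{\beta_2}Q_{f'}$;
see \cite{SS,MSS}.
\item $V^{p+1}=J+I_pR$ for $n\geq 2$ and every integer $p\geq0$; see \cite{Sa,JKSY}.
\end{enumerate}
From now on $\Omega^j$ denotes a sheaf of differential forms.
\end{notation*}

\section{Traces of endomorphisms of MCM modules}\label{sect:traces}

We write a matrix factorization of $f$ as a $\ZZ/2$-graded free module $F$ with an odd
endomorphism $\Phi$ such that $\Phi^2=f$. An element $g\in S$ kills the corresponding
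MCM module in the stable category exactly when $g=\Phi h+h\Phi$ for some odd $h$.

\begin{lemma}\label{lem:abs}
$\Jabs\subseteq\ca(R)$.
\end{lemma}

\begin{proof}
Apply a derivation $\delta$ to the entries of $\Phi^2=f$, to get
$\delta(f)=\Phi\,\delta(\Phi)+\delta(\Phi)\,\Phi$.
\end{proof}

By finite determinacy we may and do assume that $f$ is a polynomial. Let
$k_0\subseteq\CC$ be a finitely generated field containing its coefficients, with
transcendence basis $s_1,\dots,s_e$ over $\QQ$. Each $\partial/\partial s_j$ extends to
$\CC$, and then coefficientwise to $S$. By the chain rule, $\Jabs$ is generated by the
$\partial f/\partial x_i$ and the $\partial f/\partial s_j$.

\emph{Until the end of Section~\ref{sect:K} we assume $n=2p+2$ with $p\geq1$}, and we
put $d=\dim R=2p+1$.

By a \emph{model} of $R$ we mean a ring $A=O/(f)$ of one of two kinds. Either
$O=k_0[x]_{(x)}$, and we speak of the model over $k_0$, or $O$ is the local ring of an
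\'etale neighbourhood of $0\in\CC^n$, and we speak of a complex model. Put
$W=\Spec O$, $X=\Spec A$ and $U=X\setminus\{\m\}$. We keep the names $J$ and $\Jabs$ for
the ideals of $A$ with the generators above. The map $A\to R$ is faithfully flat. On
$\m$-power torsion modules, $-\otimes_AR$ is $-\otimes_{k_0}\CC$ in the first case and
the identity in the second. By \cite[Th\'eor\`eme 3]{El}, every MCM $R$-module is
extended from some complex model.

Let $M$ be an MCM module over $A$ or $R$, and let $\cE$ be the vector bundle it defines
on the punctured spectrum $U$. The periodic resolution given by a matrix factorization
yields a class $u\in\Ext^2(M,M)$, which is an isomorphism in the stable category.

\begin{definition}\label{def:trace}
For $\phi\in\End(M)$ let
\[
\Tr_M(\phi)=\tr\big(\phi\,u^p|_U\big)\in H^{2p}(U,\cO_U)=H^d_\m(A)\,,
\]
and likewise over $R$. The \emph{Chern class} of $M$ is $\gamma(M)=\Tr_M(1)$.
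\end{definition}

The map $\Tr_M$ is linear over the ring and commutes with the base change $A\to R$.

\begin{proposition}\label{prop:dual}
Let $T\subseteq H^d_\m(R)$ be the sum of the images of $\Tr_M$ over all MCM $R$-modules
$M$. Then $\ca(R)=\Ann_RT$.
\end{proposition}

\begin{proof}
An element $g$ kills $M$ in the stable category if and only if $gu^p=0$ in
$\Ext^{2p}_R(M,M)$. Put $N=\End_R(M)$. Since $\mathbf R\Gamma_\m M$ is concentrated in
degree $2p+1$, the restriction
\[
\Ext^{2p}_R(M,M)\longrightarrow H^{2p}(U,\mathcal End\,\cE)=H^d_\m(N)
\]
is injective. By local duality, an element of $H^d_\m(N)$ vanishes if and only if its
image in $H^d_\m(R)$ vanishes for every linear map $N\to R$. These maps are the
$\tr(\phi\,-)$ with $\phi\in N$, because the trace form $N\to\Hom_R(N,R)$ is a map of
reflexive modules that is bijective on $U$. Hence $gu^p=0$ if and only if
$g\Tr_M(\phi)=0$ for all $\phi$.
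\end{proof}

We now express the traces by differential forms. Fix a model. Unadorned forms are taken
over its ground field. For the model over $k_0$ we also use the absolute forms
$\Omega^j_{U/\QQ}$, which are locally free of finite rank. There are exact sequences
\begin{equation}\label{eq:conormal}
0\longrightarrow\Omega_U^{j-1}\xrightarrow{\ df\ }\Omega^j_W|_U\longrightarrow
\Omega^j_U\longrightarrow0\,,
\end{equation}
and likewise for absolute forms. Composing $p$ connecting maps gives
\[
\partial\colon H^p(U,\Omega^p_U)\longrightarrow H^{2p}(U,\cO_U)=H^d_\m(A)\,.
\]
Let $\at\in H^1(U,\mathcal End\,\cE\otimes\Omega^1_U)$ be the Atiyah class of $\cE$, and
put
\[
\tau_M(\phi)=\tr(\phi\,\at^p)\in H^p(U,\Omega^p_U)\,.
\]

\begin{lemma}\label{lem:forms}
\leavevmode
\begin{enumerate}[\quad(i)]
\item The map $\partial$ is injective. For the model over $k_0$, so is
$H^p(U,\Omega^p_{U/\QQ})\to H^p(U,\Omega^p_U)$.
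\item $\partial\tau_M(\phi)=\pm p!\Tr_M(\phi)$.
\item $H^p(U,\Omega_U^{p+1})\cong A/J$. For the model over $k_0$ we also have
$H^p(U,\Omega_{U/\QQ}^{p+1+e})\cong A/\Jabs$, and multiplication by
$ds_1\wedge\dots\wedge ds_e$ induces, up to sign, the quotient map $A/J\to A/\Jabs$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $A$ is Cohen--Macaulay, $H^0(U,\cO_U)=A$ and $H^q(U,\cO_U)=0$ for $0<q<2p$.

(i) The middle term of \eqref{eq:conormal} is free, so each of the $p$ connecting maps
is injective. The same argument applies to absolute forms, and the absolute version of
$\partial$ factors through $H^p(U,\Omega_U^p)$.

(ii) Let $\kappa\in\Ext^1_U(\Omega^1_U,\cO_U)$ be the class of \eqref{eq:conormal} for
$j=1$. On the periodic resolution of $\cE$, the Atiyah class is represented up to sign
by the matrix $d\Phi$. This matrix lifts to $\Omega^1_W|_U$, where
$\Phi\,d\Phi+d\Phi\,\Phi=df$. Thus $\kappa\circ\at=\pm u|_U$. The connecting maps of
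\eqref{eq:conormal} are contraction with $\kappa$. Contracting $\tr(\phi\,\at^p)$ with
$\kappa$ a total of $p$ times gives $\pm p!\tr(\phi\,(\kappa\circ\at)^p)$.

(iii) Multiplication by $df$ embeds $\Omega_U^{p+1}$ in $\Omega_W^{p+2}|_U$, and the
complex of free modules
\begin{equation}\label{eq:P}
P=\big(\Omega_W^{p+2}\otimes A\xrightarrow{\ df\ }\cdots\xrightarrow{\ df\ }
\Omega^n_W\otimes A\big),\qquad\text{in degrees }-p,\dots,0,
\end{equation}
restricts on $U$ to a resolution of $\Omega_U^{p+1}[p]$. By the vanishing above,
$H^p(U,\Omega_U^{p+1})=\mathbb H^0(U,P)=H^0(P)=A/J$. The absolute case is the same,
with all form degrees raised by $e$. Multiplication by $ds_1\wedge\dots\wedge ds_e$ maps
the first resolution to the second and is bijective on their last terms.
\end{proof}

\section{Extending traces to a resolution}\label{sect:log}

Choose a projective resolution $\pi\colon Y\to X$ of the model over $k_0$ that is an
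isomorphism over $U$ and whose reduced exceptional fibre $E$ is a simple normal
crossings divisor. For a complex model we use its base change. Put
\[
B=\operatorname{im}\Big(H^p\big(Y,\Omega^p_Y(\log E)(-E)\big)\longrightarrow
H^p(U,\Omega^p_U)\Big)\,.
\]
For the model over $k_0$, define $B_\QQ\subseteq H^p(U,\Omega^p_{U/\QQ})$ in the same
way with absolute forms. We first compute the annihilators of these two modules.

Take the complex model with $O=\CC[x]_{(x)}$. The Hodge filtration of $O[1/f]/O$ is
given by $F_i=f^{-i-1}I_i/O$ for $i\geq0$, and each $I_i$ is the unit ideal away from
the closed point \cite{MP}. The graded pieces of the de Rham complex are
\[
G_j=\big(\Omega_W^{n-j}\otimes\gr^F_0\to\Omega_W^{n-j+1}\otimes\gr^F_1\to\cdots\to
\Omega^n_W\otimes\gr^F_j\big),\qquad\text{in degrees }-j,\dots,0.
\]
By \cite[Lemma 2.1]{MOPW}, the $j$th Du Bois complex of $X$ is
$\underline\Omega^j_X\cong\mathbf R\mathcal Hom_W(G_j,\omega_W)[j+1]$. By
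\cite[Proposition 3.3]{St}, there is an exact triangle
$\mathbf R\pi_*\Omega_Y^j(\log E)(-E)\to\underline\Omega^j_X\to
\Omega^j_{\Spec\CC}\to$. Grothendieck duality then gives
\begin{equation}\label{eq:DB}
\mathbf R\pi_*\Omega_Y^{d-j}(\log E)[j]\cong G_j\qquad(1\leq j\leq d)\,.
\end{equation}
For $j=0$ it gives a triangle $G_0\to\mathbf R\pi_*\Omega^d_Y(\log E)\to\CC[-2p]\to$.
As $G_j$ lies in degrees at most $0$ and $p\neq2p$, we obtain
\begin{equation}\label{eq:vanish}
H^p\big(Y,\Omega_Y^{p+1+i}(\log E)\big)=0\qquad(i\geq1)\,.
\end{equation}
By faithful flatness, \eqref{eq:vanish} also holds over $k_0$.

\begin{proposition}\label{prop:annB}
We have $(\Ann B)R=J+I_pR$ and $(\Ann B_\QQ)R=\Jabs+I_pR$.
\end{proposition}

\begin{proof}
Let $\cG$ be a vector bundle on $Y$ and put $\cG'=\cG^\vee\otimes\omega_Y$. For $0<i<d$,
cup product makes the finite length modules $H^i_E(Y,\cG)$ and $H^{d-i}(Y,\cG')$ Matlis
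dual to each other. Consequently the map $H^p_E(Y,\cG)\to H^p(Y,\cG)$ is dual to
$H^{p+1}_E(Y,\cG')\to H^{p+1}(Y,\cG')$. The cokernel of the first is the image of
$H^p(Y,\cG)$ in $H^p(U,\cG)$. The kernel of the second is the cokernel of
$H^p(Y,\cG')\to H^p(U,\cG')$. Hence $B$ and $B_\QQ$ have the same annihilators as the
cokernels of the restriction maps
\begin{align*}
\rho&\colon H^p\big(Y,\Omega_Y^{p+1}(\log E)\big)\longrightarrow
H^p(U,\Omega_U^{p+1})\,,\\
\rho_\QQ&\colon H^p\big(Y,\Omega_{Y/\QQ}^{p+1+e}(\log E)\big)\longrightarrow
H^p(U,\Omega_{U/\QQ}^{p+1+e})\,,
\end{align*}
respectively.

We may compute $\cok\rho$ on the complex model above. By \eqref{eq:DB} with $j=p$, the
map $\rho$ is isomorphic to $H^0(G_p)\to\mathbb H^0(W\setminus\{\m\},G_p)$. The graded
de Rham complex for the pole order filtration $f^{-i-1}O/O$ is the complex $P$ of
\eqref{eq:P}, up to non-zero scalars in the differentials. So we have a map $G_p\to P$
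that is an isomorphism away from the closed point. Since
$\mathbb H^0(U,P)=H^0(P)=A/J$, the map $\rho$ is isomorphic to $H^0(G_p)\to H^0(P)$.
The image of the latter is generated by $I_p$. Thus $\cok\rho\cong A/(J+I_pA)$, which
proves the first formula.

Now work over $k_0$. The bundle $\Omega_{Y/\QQ}^{p+1+e}(\log E)$ contains
$ds_1\wedge\dots\wedge ds_e\wedge\Omega_Y^{p+1}(\log E)$, and the quotient is filtered
by direct sums of the bundles $\Omega_Y^{p+1+i}(\log E)$ with $i\geq1$. By
\eqref{eq:vanish} the inclusion is surjective on $H^p$. Lemma~\ref{lem:forms}(iii) now
gives $\cok\rho_\QQ\cong\cok\rho\otimes_AA/\Jabs$. Since $\cok\rho$ is cyclic, the
second formula follows from the first.
\end{proof}

To compute traces we use a splitting principle.

\begin{lemma}\label{lem:split}
Let $M$ be an MCM module over a model $A$, and let $\phi\in\End_A(M)$. There is a
proper, surjective, generically finite map $q\colon Y_1\to Y$, with $Y_1$ regular and
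integral and $E_1=q^{-1}(E)_{\mathrm{red}}$ a simple normal crossings divisor, that has
the following properties. Write $U_1=q^{-1}(U)$.
\begin{enumerate}[\quad(i)]
\item There are line bundles $L_i$ on $Y_1$ and functions $z_i\in H^0(Y_1,\cO)$ such
that $q^*\cE$ has a $\phi$-stable filtration with quotients $L_i|_{U_1}$, on which
$\phi$ acts by $z_i$. In particular
\[
q^*\tau_M(\phi)=\textstyle\sum_i z_i\,c_1(L_i)^p|_{U_1}\,.
\]
\item The map $q^*\colon H^p(U,\Omega^p_U)\to H^p(U_1,\Omega^p_{U_1})$ is injective.
If $q^*\eta$ extends to $H^p(Y_1,\Omega_{Y_1}^p(\log E_1)(-E_1))$, then $\eta\in B$.
\end{enumerate}
Here $c_1(L)\in H^1(\Omega^1)$ denotes the Atiyah class of a line bundle $L$.
\end{lemma}

\begin{proof}
Normalize $Y$ in a finite extension of its function field over which $\phi$ is
triangular. Over $U$, a $\phi$-stable flag at the generic point is a rational section
of the flag bundle of $\cE$. Blow up to make this section regular, and resolve
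singularities to obtain $Y_1$. The quotients of the flag are line bundles on $U_1$, and
they extend to the regular scheme $Y_1$. The eigenvalues $z_i$ are integral over $A$,
so they are regular on $Y_1$. Computing the Atiyah class with local connections that
preserve the flag gives the formula in (i).

The Grothendieck dual of the pullback
$\Omega_Y^{p+1}(\log E)\to\mathbf Rq_*\Omega_{Y_1}^{p+1}(\log E_1)$ is a map
\[
q_*\colon\mathbf Rq_*\Omega^p_{Y_1}(\log E_1)(-E_1)\longrightarrow
\Omega^p_Y(\log E)(-E)\,.
\]
On $U$, the composite $q_*q^*$ is an endomorphism of the vector bundle $\Omega_U^p$. It
is multiplication by $\deg q$ at the generic point, and hence everywhere. This gives
(ii).
\end{proof}

\begin{proposition}\label{prop:upper}
If $\phi^lM\subseteq\m M$ for some $l\geq1$, then $\tau_M(\phi)\in B$.
\end{proposition}

\begin{proof}
By the determinant trick, $\phi^l$ satisfies a monic polynomial whose other
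coefficients lie in $\m$. So each $z_i$ in Lemma~\ref{lem:split} vanishes on $E_1$, and
$\sum z_ic_1(L_i)^p$ is a class in $H^p(Y_1,\Omega_{Y_1}^p(-E_1))$. Now apply
Lemma~\ref{lem:split}(ii).
\end{proof}

\section{Constructing endomorphisms with prescribed traces}\label{sect:K}

In this section we prove a converse to Proposition~\ref{prop:upper}. We begin by
stating the results from $K$-theory that we need.

Consider schemes essentially of finite type over $\QQ$. Let $K$, $HH$ and $HN$ denote
non-connective $K$-theory, Hochschild homology and negative cyclic homology, the last
two taken over $\QQ$. A superscript $\cdh$ denotes hypercohomology for the cdh topology.
There are natural maps $K\to HN\to HH$, and Connes' operator factors naturally as
$HH[1]\to HN\to HH$.

\begin{theorem}[{\cite[Theorem 1.6 and \S2]{CHW}, \cite{Ha}}]\label{thm:CHW}
Let $\mathcal X$ be essentially of finite type over $\QQ$.
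\begin{enumerate}[\quad(i)]
\item The Chern character identifies the homotopy fibres of
$K(\mathcal X)\to K^{\cdh}(\mathcal X)$ and $HN(\mathcal X)\to HN^{\cdh}(\mathcal X)$.
In particular there is an exact sequence
\[
K_1^{\cdh}(\mathcal X)\oplus HN_1(\mathcal X)\to HN_1^{\cdh}(\mathcal X)\to
K_0(\mathcal X)\to K_0^{\cdh}(\mathcal X)\oplus HN_0(\mathcal X)\,.
\]
\item The Hochschild--Kostant--Rosenberg map gives
$HH_j^{\cdh}(\mathcal X)\cong\bigoplus_iH^i_{\cdh}(\mathcal X,\Omega^{i+j}_{/\QQ})$.
Under it Connes' operator corresponds to the de Rham differential.
\item If $\mathcal X$ is regular, then $K(\mathcal X)\simeq K^{\cdh}(\mathcal X)$, and
the cdh and Zariski cohomology groups of $\Omega^j_{/\QQ}$ agree.
\end{enumerate}
\end{theorem}

For regular $\mathcal X$, the resulting map
$\ch\colon K_j(\mathcal X)\to\bigoplus_iH^i(\mathcal X,\Omega^{i+j}_{/\QQ})$ is the
Chern character in Hodge cohomology \cite{We}. It is multiplicative. Up to sign
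conventions, it sends a line bundle $L$ to $\exp c_1(L)$ and a unit $v$ to $dv/v$.

Let $A$ be the model over $k_0$, and put
\[
A'=(1+tA[t])^{-1}A[t]\,.
\]
The element $t$ lies in the Jacobson radical of $A'$ and $A'/tA'=A$, so $A'$ is local.
A finitely generated $A$-module $M$ with an endomorphism $\phi$ gives an automorphism
$1-t\phi$ of $M\otimes_AA'$. Let $[M,\phi]$ be its class in $G_1(A')$, the $K$-group of
the category of finitely generated $A'$-modules. The next lemma is a form of the
familiar link between endomorphisms and this localization \cite{Gr}.

\begin{lemma}\label{lem:G1}
The group $G_1(A')$ is generated by the image of $G_1(A)$ and the classes $[M,\phi]$
with $M$ an MCM module.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the category of finitely generated $A[t]$-modules killed by an
element of $1+tA[t]$. Localization and homotopy invariance give an exact sequence
\[
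G_1(A)\longrightarrow G_1(A')\longrightarrow K_0(\mathcal T)\,.
\]
On $N\in\mathcal T$ the variable $t$ acts bijectively, and $\phi=t^{-1}$ satisfies a
monic polynomial over $A$. A finite set of generators of $N$ therefore generates an
$A[\phi]$-submodule $M$ that is finite over $A$, and
$N=M[\phi^{-1}]=M[t]/(1-t\phi)M[t]$. Since $1-t\phi$ is injective on $M[t]$, the class
$[M,\phi]$ maps to $\pm[N]$. This proves the lemma without the condition that $M$ be
MCM.

Finally, $[M,\phi]$ is additive in short exact sequences of pairs, and $\phi$ lifts to
a free resolution of $M$. So we may replace $M$ by free modules and its $d$th syzygy.
\end{proof}

\begin{proposition}\label{prop:lower}
The image of $B_\QQ$ in $H^p(U,\Omega^p_U)$ lies in the $\QQ$-span of the classes
$\tau_M(\phi)$, where $M$ runs over the MCM $A$-modules and $\phi\in\End_A(M)$.
\end{proposition}

\begin{proof}
Let $\eta\in B_\QQ$, and let $\bar\eta$ be its image in $H^p(U,\Omega_U^p)$. Put
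$X'=\Spec A'$, and let a prime denote base change along $X'\to X$. The schemes $Y'$ and
$U'$ are regular.

Step 1. The class $\eta$ extends to a class
$\tilde\eta\in H^p_{\cdh}(X,\Omega^p_{/\QQ})$. Indeed, the blow-up square of $\pi$ gives
an exact sequence
\[
H^p_{\cdh}(X,\Omega^p_{/\QQ})\longrightarrow H^p(Y,\Omega^p_{Y/\QQ})\longrightarrow
H^p_{\cdh}(E,\Omega^p_{/\QQ})\,,
\]
to which the closed point contributes nothing because $p\geq1$. A local section of
$\Omega^p_{Y/\QQ}(\log E)(-E)$ pulls back to zero on each component of $E$. The
components form a cdh cover of $E$, so the section maps to zero in the cdh sheaf of
$p$-forms on $E$. Thus the second map kills all classes coming from
$\Omega^p_{Y/\QQ}(\log E)(-E)$.

Step 2. There is $\xi\in K_1(Y')$ such that the component of $\ch(\xi|_{U'})$ in
$H^p(U',\Omega^{p+1}_{U'/\QQ})$ is $d(t\eta)$. To see this, pull $\tilde\eta$ back to
$X'$ and regard $t\tilde\eta$ as an element of $HH_0^{\cdh}(X')$. Connes' operator takes
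it to an element $\zeta\in HN_1^{\cdh}(X')$, whose image in $HH_1^{\cdh}(X')$ is
$d(t\tilde\eta)$.

Since $A'$ is local, $K_0(X')=\ZZ$. Restriction to the residue field shows that this
group injects into $K_0^{\cdh}(X')$. By Theorem~\ref{thm:CHW}(i), $\zeta$ is therefore
the sum of the images of some $\xi_0\in K_1^{\cdh}(X')$ and some element of $HN_1(X')$.
The latter maps to $HH_1(X')=\Omega^1_{A'/\QQ}$, so it contributes only to the summand
$H^0_{\cdh}(X',\Omega^1_{/\QQ})$. As $p\geq1$, the pullback $\xi$ of $\xi_0$ to
$K_1^{\cdh}(Y')=K_1(Y')$ has the required property.

Step 3. The proper pushforward of $\xi$ is a class in $G_1(A')$ with the same
restriction to $U'$ as $\xi$. By Lemma~\ref{lem:G1},
\begin{equation}\label{eq:xi}
\xi|_{U'}=\xi_1+\sum_\nu\pm[M_\nu,\phi_\nu]|_{U'}\,,
\end{equation}
where $\xi_1$ is pulled back from $K_1(U)$ and the $M_\nu$ are MCM.

Step 4. Let
\[
\lambda\colon H^p(U',\Omega^{p+1}_{U'/\QQ})\longrightarrow H^p(U,\Omega_U^p)
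\]
be induced by contracting with $\partial/\partial t$, restricting to $t=0$ and passing
to forms over $k_0$. Write $\lambda\ch$ for $\lambda$ applied to the corresponding
component of the Chern character. Then $\lambda(d(t\eta))=\pm\bar\eta$ and
$\lambda\ch(\xi_1)=0$. We claim that
\begin{equation}\label{eq:lambda}
\lambda\ch\big([M,\phi]|_{U'}\big)=\pm\tau_M(\phi)/p!\,.
\end{equation}
By Lemma~\ref{lem:split}(ii), this may be checked after pulling back to $U_1$. In
$K_1(U_1')$ the class $[M,\phi]$ becomes $\sum_i[L_i]\cdot[1-tz_i]$. Its Chern character
has component
\[
\pm\sum_i\frac{c_1(L_i)^p}{p!}\cdot\frac{d(1-tz_i)}{1-tz_i}
\]
in $H^p(\Omega^{p+1})$. The map $\lambda$ takes this to $\pm\sum z_ic_1(L_i)^p/p!$, and
\eqref{eq:lambda} follows from Lemma~\ref{lem:split}(i). Applying $\lambda\ch$ to
\eqref{eq:xi} now gives $\bar\eta=\sum_\nu\pm\tau_{M_\nu}(\phi_\nu)/p!$.
\end{proof}

We can now prove Theorem~\ref{thm:B}, with a supplement that is needed below.

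\begin{theorem}\label{thm:even}
The ideal $\ca(R)$ consists of the elements of $\Jabs+I_pR=\Jabs+V^{n/2}$ that kill
every Chern class $\gamma(M)$. It contains $\m V^{n/2}$.
\end{theorem}

\begin{proof}
The two descriptions of the larger ideal agree by (V2). Use $\partial$ and
Lemma~\ref{lem:forms}(i) to regard $B$ and $B_\QQ$, tensored with $R$, as submodules of
$H^d_\m(R)$. We claim that
\begin{equation}\label{eq:sandwich}
B_\QQ\ \subseteq\ T\ \subseteq\ B+\sum_M\CC\,\gamma(M)
\qquad\text{and}\qquad \m T\subseteq B\,.
\end{equation}
The first inclusion follows from Proposition~\ref{prop:lower} and
Lemma~\ref{lem:forms}(ii). For the others, note that $T$ is spanned by the traces on
indecomposable MCM $R$-modules. Such a module is $M\otimes_AR$ for a complex model $A$.
The image of $\Tr_M$ has finite length, so it does not change on passing from $A$ to
$R$. The ring $\End_R(M\otimes_AR)$ is local with residue field $\CC$. Hence each
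$\phi\in\End_A(M)$ is the sum of a scalar and an endomorphism to which
Proposition~\ref{prop:upper} applies. That proposition also applies to $x\phi$ for
$x\in\m$. This proves \eqref{eq:sandwich}.

Now use Propositions~\ref{prop:dual} and \ref{prop:annB}. An element of
$\ca(R)=\Ann T$ kills $B_\QQ$ and the Chern classes, so it has the stated form.
Conversely, suppose that $g=g_1+g_2$ kills the Chern classes, with $g_1\in\Jabs$ and
$g_2\in I_pR$. By Lemma~\ref{lem:abs}, $g_1$ kills $T$. So $g_2$ kills the Chern classes
as well as $B$, and therefore kills $T$. Finally $V^{n/2}=\Ann B$, so $\m V^{n/2}$
kills $T$.
\end{proof}

\section{Annihilators of branched covers}\label{sect:covers}

From here on $n\geq1$ is arbitrary. We use branched covers to remove the restriction on
$n$ and to pass from $\m V^{n/2}$ to $V^{>n/2}$. Part (ii) of the next lemma is due to
Esentepe \cite{Es}.

\begin{lemma}\label{lem:cover}
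Let $l\geq1$ and $R^\#=S[\![y]\!]/(f+y^{2l})$.
\begin{enumerate}[\quad(i)]
\item If $g\in S$ and $gy^{l-1}\in\ca(R^\#)$, then $g\in\ca(R)$.
\item If $l=1$, then $\ca(R^\#)$ is the preimage of $\ca(R)$ under
$R^\#\to R^\#/(y)=R$.
\end{enumerate}
\end{lemma}

\begin{proof}
A matrix factorization $\Phi$ of $f$ gives the matrix factorization
\[
\Phi^\#=\begin{bmatrix}\Phi&y^l\\ y^l&-\Phi\end{bmatrix}
\]
of $f+y^{2l}$. Suppose that $gy^{l-1}=\Phi^\#h+h\Phi^\#$. The coefficient of $y^{l-1}$
in the upper left block of this equation is a null-homotopy for $g$ on $\Phi$. This
proves (i).

Let $l=1$. Then $y\in\ca(R^\#)$ by Lemma~\ref{lem:abs}. If $g=\Phi h+h\Phi$, then
$\operatorname{diag}(h,-h)$ is a null-homotopy for $g$ on $\Phi^\#$. By \cite{Kn}, every
MCM $R^\#$-module is stably a summand of one given by some $\Phi^\#$. Together with (i),
this proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
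For $f+y^2$, the ideals $\Jabs$ and $V^{(n+1)/2}$ are the preimages of $\Jabs$ and
$V^{n/2}$. This follows from the generators of $\Jabs$ given in
Section~\ref{sect:traces} and from (V1). Add squares until the number of variables is
even and at least $4$. Then Theorem~\ref{thm:even} and Lemma~\ref{lem:cover}(ii) give
\begin{equation}\label{eq:weak}
\m V^{n/2}\subseteq\ca(R)\subseteq\Jabs+V^{n/2}
\end{equation}
for all $n$ and $f$.

In view of Lemma~\ref{lem:abs}, it remains to consider $g\in S$ with class in
$V^{n/2+\epsilon}Q_f$ for some $\epsilon>0$. Choose $l\geq2$ with $1/(2l)\leq\epsilon$,
and let $R^\#$ be defined by $f+y^{2l}$. The class of $y^{l-2}$ lies in
$V^{1/2-1/(2l)}Q_{y^{2l}}$. By (V1), $gy^{l-2}$ lies in the ideal $V^{(n+1)/2}$ of
$R^\#$. So \eqref{eq:weak}, applied to $R^\#$, gives $gy^{l-1}\in\ca(R^\#)$. By
Lemma~\ref{lem:cover}(i), $g\in\ca(R)$.
\end{proof}

Let $\alpha$ be the smallest spectral number of $f$, also called its minimal exponent.
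For integers $a_i\geq2$ put
\[
R_r=S[\![y_1,\dots,y_r]\!]/(f+y_1^{a_1}+\dots+y_r^{a_r})\,.
\]

\begin{corollary}\label{cor:monomial}
Let $0\leq b_i\leq a_i-2$, and put $\sigma=\alpha+\sum_i(b_i+1)/a_i$. If
$\sigma>(n+r)/2$, then $y^b\in\ca(R_r)$. If $\sigma<(n+r)/2$, then $y^b\notin\ca(R_r)$.
\end{corollary}

\begin{proof}
Since $V^\alpha Q_f=Q_f$, property (V1) gives $y^b\in V^\sigma$. This proves the first
claim. For the second, map $R_r$ onto $\CC[y]/(y_1^{a_1-1},\dots,y_r^{a_r-1})$ by
sending every $x_i$ to $0$. This kills $\Jabs$. It also kills $V^\beta Q_f$ for
$\beta>\alpha$, as these ideals are proper. By (V1), the image of $V^{(n+r)/2}$ is
spanned by the monomials $y^c$ with $\alpha+\sum(c_i+1)/a_i\geq(n+r)/2$. It does not
contain $y^b$, so Theorem~\ref{thm:A} applies.
\end{proof}

The existence of the module in the next statement is asked for in
\cite[Question 4.9]{DL}. It is the case $b_i=a_i-2$ of Corollary~\ref{cor:monomial}.

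\begin{corollary}\label{cor:DL}
If $\sum_i(1-2/a_i)<n-2\alpha$, then some MCM $R_r$-module $M$ has $\Ext^1_{R_r}(M,-)$
not killed by $\prod_iy_i^{a_i-2}$. If $\sum_i(1-2/a_i)>n-2\alpha$, there is no such
module. \qed
\end{corollary}

In the first case, the argument given with that question shows that the number of steps
in \cite[Theorem 4.6]{DL} cannot be reduced.

\begin{remark}
Take $r=1$ and $1\leq k\leq a-2$. By Corollary~\ref{cor:monomial} and
\cite[Lemma 2.2]{DL}, Theorem~\ref{thm:KHP} remains true with $y^k$ in place of
$y^{a-1}$ if $\alpha+(k+1)/a>(n+1)/2$. It becomes false if the opposite strict
inequality holds. A singularity that is not simple deforms to a suspension of a simple
elliptic one, so it has $\alpha\leq(n-1)/2$ by semicontinuity of the spectrum
\cite{St2}. For such $f$ the exponent $a-1$ is optimal. A simple singularity with
Coxeter number $h$ has $\alpha=(n-1)/2+1/h$. If $h\nmid a$, the optimal exponent is then
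$a-\lceil a/h\rceil$. If $h\mid a$, the corollary shows that it is this number or one
less.
\end{remark}

\section{Examples}\label{sect:egs}

We first treat cones, where the Chern classes can be identified.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Here $n=2p+2$, the ideal $\Jabs$ is generated by forms, $V^{n/2}=J+\m^m$ and
$V^{>n/2}=J+\m^{m+1}$. By Theorem~\ref{thm:A}, the ring $R/\ca(R)$ is graded and
vanishes above degree $m$. Its degree $m$ part is
\[
(\ca(R)+V^{n/2})/\ca(R)=(\Ann T+\Ann B)/\Ann T\,.
\]
Since $H^d_\m(R)$ is the injective hull of $\CC$, Matlis duality shows that this has the
same dimension as $T/(T\cap B)$. By \eqref{eq:sandwich} and Lemma~\ref{lem:forms}, the
latter is the span of the classes $\tau_M(1)=\pm p!\ch_p(\cE)$ in $H^p(U,\Omega^p_U)/B$.

Take for $Y$ the blow-up of the closed point, so that $E=Z$. Put
$\mathcal A=\Omega_Y^p(\log E)|_E$. The grading gives
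\[
H^p(U,\Omega_U^p)=\bigoplus_{j\in\ZZ}H^p(Z,\mathcal A(j))\,.
\]
The summands with $j\geq0$ form $H^p(Y,\Omega_Y^p(\log E))$, and those with $j>0$ form
$B$. There is an exact sequence $0\to\Omega_Z^p\to\mathcal A\to\Omega_Z^{p-1}\to0$,
whose connecting map is multiplication by the hyperplane class $H$, up to sign. By the
Lefschetz theorem, the kernel of $H^p(Z,\Omega^p_Z)\to H^p(Z,\mathcal A)$ is
$\CC\cdot H^{p}$. So the restriction to $U$ of a class in $H^p(Y,\Omega_Y^p)$ lies in
$B$ exactly when its restriction to $Z$ is a multiple of the $p$th power of $H$.

For an MCM module $M$, the bundle $\cE$ extends to a coherent sheaf on the regular
scheme $Y$ over a suitable complex model. The Chern character of this sheaf restricts to
an algebraic class on $Z$. Conversely, pull a vector bundle on $Z$ back to $U$, extend
it to a finitely generated module, and let $M$ be the $d$th syzygy. This changes $\ch_p$
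on $U$ only by a sign. The classes $\ch_p$ of vector bundles span the algebraic classes
in $H^{2p}(Z,\QQ)$. Hence $T/(T\cap B)$ is the complex span of the algebraic classes
modulo the $p$th power of $H$, which gives the formula.
\end{proof}

\begin{example}
Let $Z$ be a smooth quartic surface with Picard number $\varrho$. The ideals $J$ and
$\Jabs$ agree below degree $4$, and $m=4$. So the Hilbert function of $R/\ca(R)$ is
\[
1,\ 4,\ 10,\ 16,\ \varrho-1\,.
\]
The Fermat quartic has $\varrho=20$ and $\ca(R)=(x_1^3,\dots,x_4^3)+\m^5$. A quartic
with $\varrho=1$ has $\ca(R)=J+\m^4$. In both cases $R/J$ has length $81$.
\end{example}

\begin{example}
Let $f$ be a form of degree $D$ in $n$ variables, with $D\leq n(D-2)/2$. If its
coefficients are algebraically independent over $\QQ$, then $\Jabs=J+\m^D$ contains
$V^{n/2}$, and so $\ca(R)=J+\m^D$. If instead its coefficients are algebraic numbers,
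then $\ca(R)$ agrees with $J$ in all degrees below $n(D-2)/2$. Thus the size of
$\ca(R)$ depends on the field of definition.
\end{example}

\begin{example}
Let $f=x_1^{a_1}+\dots+x_n^{a_n}$, where one of the $a_i\geq2$ is odd and prime to all
the others. Then $n/2$ is not a spectral number, and
\[
\ca(R)=(x_1^{a_1-1},\dots,x_n^{a_n-1})+
\Big(x^b\ \Big|\ \sum_i\frac{b_i+1}{a_i}>\frac n2\Big)\,.
\]
For the curves $x^4+y^3$ and $x^5+y^3$ studied in \cite[\S5]{DL}, this gives $(x,y)^2$
and $(x^3,xy,y^2)$. These are the conductors of $\CC[\![t^3,t^4]\!]$ and
$\CC[\![t^3,t^5]\!]$, in agreement with Theorem~\ref{thm:Es}.
\end{example}

\begin{question}
Our proofs use the smoothness of the punctured spectrum. Does Theorem~\ref{thm:A} hold
for non-isolated hypersurface singularities, with Saito's microlocal $V$-filtration
\cite{Sa} in place of $V$?
\end{question}

\end{document}
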